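\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem*{question}{Question}
\theoremstyle{definition}\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\area}{\operatorname{area}}

\title[Horizons for Fully Nonlinear Equations]{Existence and Regularity of Outermost Horizons for Fully Nonlinear Curvature Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the outermost horizon exists, and is a regular embedded surface with a priori curvature and area bounds, for fully nonlinear uniformly elliptic curvature equations on $3$-manifolds that satisfy a one-sided condition under change of orientation. We also solve the Plateau problem for these equations and extremal curves. No variational structure and no convexity are assumed.
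\end{abstract}

\maketitle

Apparent horizons are not critical points of a functional, but their regularity theory relies on one: the leading term of their equation is the first variation of area. We answer the following question in dimension three, for a class that includes every uniformly elliptic equation which is independent of the orientation.

\begin{question}
Consider a uniformly elliptic equation $F(x,\nu,A)=0$ for the position, normal, and second fundamental form of a surface, which is not variational even to leading order. Do two barriers enclose a regular embedded solution? Is there an outermost one? Can the Plateau problem be solved?
\end{question}

\section{Introduction, Overview, Notation}

Let $(\Omega,g)$ be a compact connected smooth Riemannian $3$-manifold with non-empty boundary and interior $\Omega^\circ$. We write $t=\dist(\cdot,\partial\Omega)$ and $d=\min(t,1)$. A surface with unit normal $\nu$ has second fundamental form $A=\nabla\nu$ and mean curvature $H=\tr A$. Boundaries carry the outward normal, so that small balls have $A>0$.

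We consider functions $F(x,\nu,A)$ of a point $x\in\Omega$, a unit vector $\nu\in T_x\Omega$, and a symmetric form $A$ on $\nu^\perp$. For constants $0<\lambda\le1\le\Lambda$ and $L\geq 0$ we assume:
\begin{itemize}
\item[(F1)] $\lambda\tr A'\le F(x,\nu,A+A')-F(x,\nu,A)\le\Lambda\tr A'$ if $A'\ge0$, and $|F(x,\nu,0)|\le L$.
\item[(F2)] $F$ changes by at most $L(1+|A|)\ell$ when $(\nu,A)$ is parallel transported along a curve of length $\ell$, or rotated through an angle $\ell$.
\item[(F3)] $F(x,\nu,A)+F(x,-\nu,-A)\le L$.
\end{itemize}
The first two conditions are uniform ellipticity and Lipschitz dependence on $(x,\nu)$. The third holds, for suitable $L$, in each of these cases:
\begin{itemize}
\item $F$ is odd in $(\nu,A)$, so that the equation does not depend on the choice of normal. Such $F$ need not be convex or concave in $A$.
\item $F=a^{ij}(x,\nu)A_{ij}+b(x,\nu)$ with $a^{ij}$ even in $\nu$.
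\item $F$ is concave in $A$ and even in $\nu$.
\item $F=H-f(|A|^2-H^2/2)$ is a Weingarten operator with $f$ bounded below.
\end{itemize}
The operators $H+\tr_\Sigma p$ and $H-|\tr_\Sigma p|$ of an initial data set $(\Omega,g,p)$, whose solutions are the apparent horizons and the generalized apparent horizons of \cite{BK}, belong to the second case.

\begin{definition}
Divide the components of $\partial\Omega$ into a non-empty outer boundary $\partial_1\Omega$ and a possibly empty inner boundary $\partial_2\Omega$. A trapped region is a compact domain $E\subset\Omega\setminus\partial_1\Omega$ that contains a neighborhood of $\partial_2\Omega$ and is bounded in $\Omega^\circ$ by a closed embedded $C^2$-surface $\partial E$ on which $F\le0$.
\end{definition}

When the principal part of $F$ is $H$, the existence of a largest trapped region is due to L. Andersson and J. Metzger \cite{AM} and to M. Eichmair \cite{E2}, who thereby proved a conjecture of H. Bray and T. Ilmanen. The Plateau problem for apparent horizons was solved in \cite{E1}. These papers use Jang's equation and a stability inequality, together with area bounds obtained by calibration or by surgery. For variational equations one has the regularity theorems of Fleming \cite{Fl} and of Almgren, Schoen, and Simon \cite{ASS}.

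For general $F$ there is no first variation formula, no area comparison, and no stability inequality. The existence results that we know for such equations concern graphs, star-shaped surfaces, or locally convex surfaces; see \cite{CNS,Ge,ClS,Sm,Be}. Curvature estimates are known for graphs and multigraphs \cite{Si,FGM}, and for discs when an area bound is given \cite{SS}. Our main result assumes nothing about the shape, topology, or area of the surfaces.

\begin{theorem}\label{thm:outermost}
Let $F$ satisfy (F1)--(F3). Assume that $F>0$ on $\partial_1\Omega$ and that there is a non-empty trapped region. Then there is a trapped region which contains all others. Its boundary $\Sigma$ is a closed embedded $C^{2,\alpha}$-surface on which $F=0$. For $x\in\Sigma$,
\begin{equation}\label{eq:estimates}
|A|(x)\le\frac{C}{d(x)},\qquad \area\big(\Sigma\cap B(x,d(x)/2)\big)\le C\,d(x)^2,
\end{equation}
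where $C$ and $\alpha$ depend only on $(\Omega,g)$, $\lambda$, $\Lambda$, and $L$.
\end{theorem}

If $F$ is smooth, so is $\Sigma$, by Schauder theory. The same construction solves the Plateau problem for curves on the boundary. Here either sign in (F3) will do, so that convex operators which are even in $\nu$ are covered as well.

\begin{theorem}\label{thm:plateau}
Let $F$ satisfy (F1) and (F2), and let $F(x,\nu,A)+F(x,-\nu,-A)$ be bounded above or bounded below. Let $\partial\Omega=D\,\dot\cup\,\Gamma\,\dot\cup\,D'$, where $D$ and $D'$ are non-empty open sets whose common boundary $\Gamma$ is a possibly empty union of disjoint smooth closed curves. Assume that $F>0$ on $\bar D$ for the outward normal and that $F<0$ on $\bar D'$ for the inward normal.

Then there is a properly embedded $C^{2,\alpha}$-surface $\Sigma\subset\Omega^\circ$ which separates $D$ from $D'$, has $\bar\Sigma\setminus\Sigma=\Gamma$, and solves $F=0$ for the normal pointing towards $D$. It has finite area, satisfies \eqref{eq:estimates}, and approaches $\Gamma$ non-tangentially to $\partial\Omega$.
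\end{theorem}

For example, if $F(x,\nu,0)=0$, then every smooth Jordan curve on the boundary of a uniformly convex body in $\R^3$ bounds an embedded solution.

The dimension is optimal. Following Morgan \cite{Mo}, Mooney and Yang \cite[Theorem 1.1]{MY} found an even analytic elliptic integrand on $\R^4$ whose critical points foliate both sides of the cone over the Clifford torus. By the maximum principle, every solution spanning that torus lies in the cone, so none is regular. We do not know whether (F3) can be dropped, and we do not prove that $\Sigma$ is differentiable up to $\Gamma$.

The proof runs as follows. In Section \ref{sec:perron} we replace $F$ by an operator $F_j$ that equals $H$ where the curvature is very large. Perron's method then produces a regular solution, but without useful estimates. In Section \ref{sec:gaps} we construct two kinds of enlargements, which the maximality of this solution forbids. The first fills a thin gap between two sheets. The second spans a loop by a thin film, and uses (F3). In Section \ref{sec:estimate} we deduce a curvature bound independent of $j$, so that the truncation is never active. The key is the Bernstein theorem of Appendix \ref{sec:bernstein}: the two obstructions force genus zero and, without any divergence structure, quadratic area growth. The theorems are proved in Section \ref{sec:proofs}.

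Several devices are adapted from other work. Modifying an operator at large Hessians goes back to Krylov \cite{Kr}. Perron's method for sets appears in \cite{ClS}, building on \cite{HL}. Films are constructed in covering spaces in \cite{Br}, and thickening by balls of variable radius is used in \cite{Ca}. One-sided minimization excludes close sheets in \cite{W2,E2}. Further sources are named in the appendix.

We quote three standard results. Here $P$ denotes perimeter.
\begin{itemize}
\item[(R1)] Let $E$ be a set of locally finite perimeter in a Riemannian $3$-manifold. Suppose that locally $P(E;O)\le P(Y;O)+C|E\triangle Y|$ whenever $E\triangle Y\Subset O$. Then $E$ agrees almost everywhere with a closed domain with embedded $C^{1,\alpha}$-boundary. See \cite{Ta} and \cite[Appendix A]{E1}.
\item[(R2)] Let $u$ be a viscosity solution of a uniformly elliptic equation $\Psi(y,D^2u)=0$ in two variables, with $|\Psi(y,X)-\Psi(y',X)|\le C(1+|X|)|y-y'|^{\beta}$. Then $u$ is $C^{2,\alpha}$ for some $\alpha>0$, with interior estimates. This combines \cite{Ni} with \cite[Theorem 8.1]{CC}.
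\item[(R3)] A complete two-sided stable minimal surface in $\R^3$ is flat \cite{dCP,FCS}.
\end{itemize}
We apply (R2) to $C^{1,\beta}$-graphs that solve $F=0$, by inserting $u(y)$ and $Du(y)$ into the equation. In particular, curvature bounds imply local $C^{2,\alpha}$-bounds.

Constants that depend only on $(\Omega,g),\lambda,\Lambda,L$ are called \emph{structural}. The following notation is used for every operator in the paper.

\begin{definition}
If $f$ is $C^2$ and $\nabla f(x)\neq0$, then $F[f](x)$ is the value of $F$ on the level set of $f$ through $x$, with normal $\nabla f/|\nabla f|$. A closed set $Z$ is $F$-trapped at $x\in Z$ if $F[f](x)\le0$ for every such $f$ whose restriction to $Z$ has a local maximum at $x$.
\end{definition}

A $C^2$-domain is trapped exactly when $F\le0$ on its boundary. If $E$ is trapped and $Z$ is trapped at the points of $Z\setminus E$, then $E\cup Z$ is trapped. The closure of a union of trapped sets is trapped: subtract $|\cdot-x|^4$ to make the maximum strict, and pass to the limit at the nearby maxima on members of the union.

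\section{Solving $F_j=0$ by Perron's method}\label{sec:perron}

In this section $F$ satisfies (F1)--(F3). Choose a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,0]$, $\chi=0$ on $[T,\infty)$, and $|\chi'|\le2/T$. For $j\ge1$ put
\[
F_j=H+\chi\big(\log(d\,|A|/j)\big)\,(F-H).
\]
Where $\chi'\ne0$ we have $|A|\ge1$ and hence $|F-H|\le C|A|$. So differentiating the cut-off changes the ellipticity constants by at most $C/T$. We fix a structural $T$ so large that $F_j$ satisfies (F1) with the constants $\lambda/2$, $2\Lambda$, $L$.

Since $H$ is odd and the cut-off is even, $F_j$ satisfies (F3). It satisfies (F2) for rotations, and for parallel transport with $C/d$ in place of $L$. For a structural $C_0$,
\begin{equation}\label{eq:trunc}
F_j=F\ \text{ where } d\,|A|\le j,\qquad |F_j-H|\le h:=C_0\,j/d .
\end{equation}
We take $j\ge C_0$ and put $\mu=j^2/d$, so that $h\le\mu$.

Let $\varphi$ be a smooth function on $\partial\Omega$ such that $F>0$ on $\partial \Omega$ wherever $\varphi\ge0$, and let $D=\{\varphi>0\}$. Extend $\varphi$ to a collar so that it is constant along normal geodesics. After multiplying $\varphi$ by a small constant we have, for $j$ above a structural bound,
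\[
F_j[s\varphi-t]=F[s\varphi-t]>0\quad\text{on }\{0< t\le\varphi\},\quad 0\le s\le1 .
\]

\begin{lemma}\label{lem:collar}
A compact set $Z\subset\Omega\setminus D$ that is $F_j$-trapped in $\Omega^\circ$ is disjoint from $\{t<\varphi\}$.
\end{lemma}

\begin{proof}
Otherwise $Z\cap\{t+\delta\le\varphi\}$ is non-empty for some $\delta>0$. Let $s\le1$ be the minimum of $(t+\delta)/\varphi$ on this compact set. It is attained in $\Omega^\circ$, because $Z\cap D=\emptyset$. There $s\varphi-t$ has a local maximum on $Z$, which contradicts $F_j[s\varphi-t]>0$.
\end{proof}

For a measurable set $E$, let $\spt E$ be the set of points of $\Omega^\circ$ all of whose neighborhoods meet $E$ in positive measure.

\begin{definition}
The class $\mathcal A_j$ consists of the sets $E\subset\Omega^\circ$ of locally finite perimeter such that:
\begin{itemize}
\item[(a)] $P(X\cup E;O)\le P(X;O)+\int_{E\setminus X}\mu$ whenever $O$ is open and $E\setminus X\Subset O\Subset\Omega^\circ$;
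\item[(b)] $\spt E$ is $F_j$-trapped;
\item[(c)] the closure of $\spt E$ in $\Omega$ is disjoint from $D$.
\end{itemize}
\end{definition}

Property (a) passes to finite unions, by applying it to one set at a time. Taking for $X$ the set $E$ with a ball removed, we see that (a) bounds the perimeter locally. By lower semicontinuity, (a) passes to countable unions. So does (b), and so does (c) by Lemma \ref{lem:collar}. Therefore $\mathcal A_j$ has an element $E_j$ of largest volume, and $E_j$ contains every other element up to a null set.

To verify (a) we use calibrations. Let $X$ and $S\Subset O$ be disjoint sets of locally finite perimeter. Let $\xi$ be a Lipschitz vector field with $|\xi|\le1$ on $\bar S$. Assume that $\xi$ is the outer normal of $S$ at almost every point of the reduced boundary $\partial^*S$ where $X$ has density zero. Then
\begin{equation}\label{eq:calib}
P(X\cup S;O)-P(X;O)=\mathcal H^2(\partial^*S\setminus\partial^*X)-\mathcal H^2(\partial^*S\cap\partial^*X)\le\int_S\dv\xi
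\end{equation}
by the divergence theorem. In particular, every trapped region belongs to $\mathcal A_j$ for large $j$ when $D=\partial_1\Omega$: extend its normal to a field $\xi$, take $S=E\setminus X$, and use \eqref{eq:trunc}.

\begin{proposition}\label{prop:Ej}
Up to a null set, $E_j$ is a closed domain in $\Omega^\circ$ whose boundary $\Sigma_j$ is an embedded $C^{2,\alpha}$-surface with $F_j=0$. Moreover,
\begin{equation}\label{eq:outer}
P(E_j;O)\le P(Y;O)+\int_{Y\setminus E_j}h\qquad\text{if } Y\supset E_j \text{ and } Y\setminus E_j\Subset O\Subset\Omega^\circ .
\end{equation}
\end{proposition}

\begin{proof}[Proof of \eqref{eq:outer} and of $C^{1,\alpha}$-regularity]
Write $E=E_j$. Fix a compact set $K\subset O$, and let $Y$ minimize $P(Y;O)+\int_{Y\setminus E}h$ among the sets with $E\subset Y\subset E\cup K$. We show that $Y\in\mathcal A_j$. Then $Y=E$ almost everywhere, and \eqref{eq:outer} follows.

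Property (c) is clear. For (a), let $Y\setminus X\Subset\Omega^\circ$ and $X'=X\cup E$. We compute perimeters in a large precompact open set. The set $X'\cap Y$ is a competitor contained in $Y$, so $P(Y)\le P(X'\cap Y)$. Hence
\[
P(X\cup Y)\le P(X')+P(Y)-P(X'\cap Y)\le P(X')\le P(X)+\int_{E\setminus X}\mu .
\]

For (b), suppose that $f$ has the strict local maximum $0$ on $\spt Y$ at a point $x\notin\spt E$, with $\nabla f(x)\neq0$. Assume that $H[f]+h>0$ at $x$. Let $S$ be the part of $Y\cap\{f>-\epsilon\}$ near $x$, and let $\xi=\nabla f/|\nabla f|$. For almost every small $\epsilon>0$, the divergence theorem gives $P(Y)-P(Y\setminus S)\ge\int_S\dv\xi>-\int_Sh$. This contradicts the minimality of $Y$. So $F_j[f]\le H[f]+h\le0$ at $x$, and (b) follows.

Now let $Y$ be any compactly supported modification of $E$. Apply (a) to $E\cap Y$ and \eqref{eq:outer} to $E\cup Y$, and use $P(E\cap Y)+P(E\cup Y)\le P(E)+P(Y)$. This gives $P(E)\le P(Y)+\int_{E\triangle Y}\mu$, so (R1) applies.
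\end{proof}

From now on $E_j$ is the closed representative. The next lemma expresses its maximality in the form that we need.

Say that a closed set $Z$ is \emph{calibrated on} an open set $V$ if it is a $C^2$-domain near $\bar V$, and its outer normal extends to a Lipschitz field $\xi$ with $|\xi|\le1$ and $\dv\xi\le\mu$ on $Z\cap\bar V$.

\begin{lemma}\label{lem:fill}
Let $V\Subset\Omega^\circ$ be open, and let $Z$ be the closure of a countable union of sets $Z_i$ that are calibrated on $V$. Assume that $Z\cap\partial V\subset E_j$ and that $Z$ is $F_j$-trapped at every point of $(Z\cap V)\setminus E_j$. Then $Z\cap V\subset E_j$.
\end{lemma}

\begin{proof}
The boundary of $(Z_i\cap V)\setminus E_j$ lies in $\partial Z_i\cup\Sigma_j$, so this set has finite perimeter. Given $X$ as in (a), put $X'=X\cup E_j$ and $S=(Z_i\cap V)\setminus X'$.

Consider a point of $\partial^*S$ at which $X'$ has density zero. It is not in the $C^1$-domain $E_j$. Hence it is not in $\partial V$, and so it lies in $V$. There the density of $S$ is that of $Z_i$, so the point lies on $\partial Z_i$ and the two normals agree. Thus \eqref{eq:calib} applies to $X'$ and $S$. Together with (a) for $E_j$, it proves (a) for $E_j\cup(Z_i\cap V)$.

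The union of these sets has property (a). Its support is the closed set $E_j\cup(Z\cap V)$, which is trapped and satisfies (c). The claim follows from the maximality of $E_j$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:Ej}]
By (b), $\Sigma_j$ satisfies $F_j\le0$ in the viscosity sense. To prove the opposite inequality, suppose that $x\in\Sigma_j$, that $f(x)=0$ and $\{f\le0\}\subset E_j$ near $x$, and that $F_j[f](x)<0$.

Let $f'=f+|\cdot-x|^4$, and let $V$ be a small ball about $x$ such that $F_j[f']<0$ on $\bar V$. For small $\epsilon>0$ the set $Z=\{f'\le\epsilon\}$ satisfies $Z\cap\partial V\subset E_j$. It is calibrated by $\nabla f'/|\nabla f'|$, whose divergence is $H[f']<h\le\mu$. By Lemma \ref{lem:fill}, $x$ is an interior point of $E_j$, a contradiction.

So $\Sigma_j$ is locally the graph of a viscosity solution of $F_j=0$, and (R2) applies.
\end{proof}

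\section{Gaps and films}\label{sec:gaps}

In this section we construct the two kinds of sets $Z$ to which Lemma \ref{lem:fill} will be applied.

\begin{definition}
An oriented embedded surface in $\R^3$ has an $\eta$-gap at scale $r$ if, in some Euclidean coordinates $(y',y_3)$, it contains the graphs of two functions $-\eta r\le u_1<u_2\le\eta r$ over the disc $\{|y'|\le r\}$, and its normal points upwards along the graph of $u_1$.
\end{definition}

\begin{lemma}\label{lem:gap}
There are structural constants $\eta,c_0,C_1>0$ with the following property. In normal coordinates on any ball $B(x,c_0d(x))$, the surface $\Sigma_j$ has no $\eta$-gap at a scale $r\ge C_1d(x)/j^2$.
\end{lemma}

\begin{proof}
Given a gap, let
\[
V=\{|y'|<r,\ u_1<y_3<u_2\},\qquad f=|y'|-\frac r2-\frac{My_3^2}{r},\qquad Z=\{f\le0\}.
\]
Here $M$ is fixed by $4\Lambda-\lambda M/4=-2$, and $\eta=1/(2M)$. The set $Z$ misses the lateral boundary of $V$, so $Z\cap\partial V\subset\Sigma_j$.

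On $\bar V$, the Euclidean principal curvatures of the surface of revolution $\partial Z$ lie in $[0,2/r]$ and in $[-2M/r,-M/(2r)]$. Since $r\le c_0$, ellipticity gives $F_j\le(-2+Cc_0)/r$ there. This is negative if $c_0$ is small. The field $\nabla f/|\nabla f|$, cut off in $\{|y'|\le r/4\}$, has divergence at most $C/r$ on $\bar V$. It calibrates $Z$ if $C_1$ is large.

By Lemma \ref{lem:fill}, the points just above $(0,u_1(0))$ belong to $E_j$. So the outer normal of $E_j$ points downwards there.
\end{proof}

Given $\eta$, fix a small $\eta'>0$. Call a point $x$ of a surface in $\R^3$ \emph{flat at scale $r$} if the closed intrinsic ball of radius $4r$ about $x$ is compact and $|A|\le\eta'/r$ on it.

\begin{lemma}\label{lem:pack}
Let $\Sigma\subset\R^3$ be an oriented embedded surface without $\eta$-gaps at scale $r$. Suppose that $x_1,x_2$ are flat at scale $r$, that $|x_1-x_2|\le\eta'r$, and that $|\nu(x_1)-\nu(x_2)|\le\eta'$. Then they lie on the same graph in $\Sigma$ over the disc of radius $r$ in $T_{x_1}\Sigma$. The points that are flat at scale $r$ and lie in a given ball of radius $R\ge r$ have total area at most $C(\eta)R^3/r$.
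\end{lemma}

\begin{proof}
Each $x_i$ lies on a graph over this disc with upward normal, small gradient, and height at most $C\eta'r\le\eta r$. The two graphs are equal or disjoint, and disjoint graphs would form a gap.

For the second claim, cover the product of the ball and the unit sphere by $C(R/r)^3$ cells of size $\eta'r\times\eta'$. The flat points $x$ with $(x,\nu(x))$ in a given cell lie on one graph, whose area is at most $Cr^2$.
\end{proof}

\begin{lemma}\label{lem:sheets}
Let $E_k$ be closed domains in an open subset of $\R^3$ whose boundaries have locally uniform curvature and $C^{2,\alpha}$-bounds. Suppose that on each compact set, and for each small $r$, $\partial E_k$ has no $\eta$-gap at scale $r$ when $k$ is large. Then a subsequence of $\partial E_k$ converges to a closed set, each point $p$ of which has a neighborhood where one of the following holds for all large $k$:
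\begin{itemize}
\item[(i)] $\partial E_k$ is a single graph;
\item[(ii)] $\partial E_k$ consists of two graphs $u^1_k<u^2_k$, and $E_k$ is the region between them.
\end{itemize}
The graphs converge in $C^2$, and their limits pass through $p$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:pack} bounds the area locally. So, locally, a subsequence consists of a fixed number of converging graphs. By embeddedness, the limits that pass through $p$ are tangent there, so they lie in a slab $|y_3|\le\eta r/2$ at a small scale $r$. Of any two of the approximating graphs, the lower one therefore has downward normal. By reflection, the upper one has upward normal. There cannot be a third.
\end{proof}

We turn to films. A \emph{model operator} is a function $G(\nu,A)$ on $\R^3$, independent of position, which is elliptic with constants $\lambda/2$ and $2\Lambda$, has $G(\nu,0)=0$, changes by at most $L|A|\ell$ under rotation through an angle $\ell$, and satisfies
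\begin{equation}\label{eq:subodd}
G(\nu,A)+G(-\nu,-A)\le0 .
\end{equation}

\begin{lemma}\label{lem:film}
Let $G$ be a model operator, and let $\gamma\subset B_\rho\subset\R^3$ be a smooth simple closed curve. There is a compact set $Z_0$ with $\gamma\subset Z_0\subset\bar B_\rho$ that is $G$-trapped at every point of $Z_0\setminus\gamma$. It meets every closed curve $\beta\not\subset\bar B_\rho$ that has odd linking number with $\gamma$.
\end{lemma}

\begin{proof}
Let $\pi$ be the double cover of $\R^3\setminus\gamma$ defined by the linking number modulo two. The set $\{|y|\ge\rho\}$ lifts to two copies $X^+$ and $X^-$. Consider the closed trapped subsets of the cover whose intersection with $X^+$ is bounded. Balls have $G>0$, so these sets miss $X^+$: otherwise test with $|y|$ at a farthest point. Complements of balls have $G<0$, so $X^-$ is one of these sets.

The closure $\hat E$ of the union of these sets is again one of them, and it is the largest. Since $\hat E\supset X^-$ and $\hat E\cap X^+=\emptyset$, the set $Z_0=\gamma\cup\pi(\partial\hat E)$ is a compact subset of $\bar B_\rho$. The curve $\beta$ lifts to a path from $X^-$ to $X^+$, so it meets $Z_0$.

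It remains to show that $\partial\hat E$ is trapped. Let $f|_{\partial\hat E}$ have the local maximum $0$ at $x$, with $\nabla f(x)\ne0$. Near $x$ the set $\{f>0\}$ is connected and misses $\partial\hat E$. If it lies outside $\hat E$, then $G[f](x)\le0$ because $\hat E$ is trapped.

Suppose that it lies inside $\hat E$. If $G[-f](x)<0$, we could add to $\hat E$ the part of $\{-f+|\cdot-x|^4\le\epsilon\}$ in a small ball about $x$, and obtain a larger trapped set. So $G[-f](x)\ge0$, and \eqref{eq:subodd} gives $G[f](x)\le0$.
\end{proof}

The film has no thickness, and it is only weakly trapped. The next lemma corrects both defects.

\begin{lemma}\label{lem:thick}
Let $G$ and $Z_0$ be as above. Let $G_k(y,\nu,A)$ be operators with common ellipticity constants that converge locally uniformly to $G$. Given $\epsilon\in(0,1/2)$, let
\[
s(y)=\epsilon+\delta|y|^2,\qquad Z=\bigcup_{y\in Z_0}\bar B(y,s(y)).
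\]
If $\delta>0$ is small, then for all large $k$ the compact set $Z$ is $G_k$-trapped at each of its points $x$ with $\dist(x,\gamma)>2\epsilon$.
\end{lemma}

\begin{proof}
We may assume that $s\le2\epsilon$ on $Z_0$. Let $f$ be a test function for $Z$ at $x$, and let its level set have normal $\nu$ and second fundamental form $A$ there. Then $x=y+s_0\nu$ for some $y\in Z_0\setminus\gamma$, where $s_0=s(y)$, and all eigenvalues of $A$ are at most $1/\epsilon$.

If $A$ has an eigenvalue below $-M/\epsilon$, with $M$ large in terms of the ellipticity constants, then $G_k(x,\nu,A)<0$ for large $k$. So assume that $|A|\le C/\epsilon$. It suffices to show that $G(\nu,A)\le-c\delta$ with $c>0$ independent of $x$ and $f$.

Extend $A$ by $A\nu=0$. Writing the level set as a graph over its tangent plane, we may assume that $f(x+w)=\nu\cdot w+\frac12A(w,w)+o(|w|^2)$. Put $\tau=(1+s_0|A|)^{-1}$ and
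\[
\Psi(y+z)=y+z+s(y+z)\,\frac{\nu+\tau Az}{|\nu+\tau Az|}.
\]
Then $\Psi(Z_0)\subset Z$ and $\Psi(y)=x$, so $f\circ\Psi$ has a local maximum on $Z_0$ at $y$. Expanding to second order in $z$, we find at $y$
\begin{align*}
\nabla(f\circ\Psi)&=\nu+2\delta y,\\
\nabla^2(f\circ\Psi)&=A+2\delta I+s_0\tau(2-\tau)A^2+s_0^2\tau^2A^3\ \ge\ A+2\delta I+s_0\tau A^2 .
\end{align*}
Note that $s_0\tau\ge c\epsilon$, and that the gradient differs from $\nu$ by at most $2\delta\rho$. Since $Z_0$ is trapped at $y$, the properties of $G$ give
\[
0\ge G[f\circ\Psi](y)\ge G(\nu,A)-C\delta\rho|A|+c\,(\delta+\epsilon|A|^2).
\]
Thus $G(\nu,A)\le-c\delta+C\delta^2\rho^2/\epsilon$, which is at most $-c\delta/2$ for small $\delta$.
\end{proof}

\section{A curvature estimate independent of $j$}\label{sec:estimate}

\begin{theorem}\label{thm:curv}
There are structural constants $C$ and $j_0$ such that $d\,|A|\le C$ on $\Sigma_j$ for all $j\ge j_0$.
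\end{theorem}

\begin{proof}
Suppose not. Then there are operators satisfying (F1)--(F3) with the same constants, integers $j_k\to\infty$, and corresponding sets $E_k$, with points $z_k\in\Sigma_k=\partial E_k$ at which $d\,|A|\to\infty$.

Let $x_k$ maximize $(d(z_k)/2-\dist(z_k,\cdot))|A|$ on $\Sigma_k$. Put $Q_k=|A|(x_k)$ and $d_k=d(x_k)$. Then $Q_kd_k\to\infty$, and $|A|\le2Q_k$ on balls $B(x_k,R_k/Q_k)$ with $R_k\to\infty$.

Take normal coordinates at $x_k$ and dilate them by $Q_k$. We keep the names $E_k$ and $\Sigma_k$. The metrics converge smoothly to the Euclidean metric on $\R^3$. The rescaled operators are $Q_k^{-1}F_{j_k}(\cdot,\nu,Q_kA)$. They are equicontinuous, their Lipschitz constants in the position tend to zero, and the additive constants in (F1)--(F3) are divided by $Q_k$. So a subsequence converges locally uniformly to a model operator $G$.

By (R2) the $\Sigma_k$ satisfy local $C^{2,\alpha}$-bounds. Therefore any limit sheet of the $\Sigma_k$ solves $G=0$, and the limit through the origin has $|A|=1$ there. After passing to a subsequence, we are in one of two cases.

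\emph{Case 1: $Q_kd_k/j_k\to\infty$.} The rescaled function $h$ tends to zero locally uniformly, so $G=H$ by \eqref{eq:trunc}. The surfaces $\Sigma_k$, pointed at the origin, subconverge to a complete two-sided immersed minimal surface $\Sigma$.

Let $\psi\ge0$ be smooth with compact support on $\Sigma$. Transplant the field $\psi\nu$ to $\Sigma_k$. For small fixed $s>0$, let $Y_k$ be the union of $E_k$ and the region swept out by moving $\Sigma_k$ through $s'\psi\nu$, $0\le s'\le s$. The boundary of $Y_k$ is contained in the image of $\Sigma_k$ at $s'=s$. Letting $k\to\infty$ in \eqref{eq:outer}, we see that the variation $s\psi\nu$ does not decrease the area of $\Sigma$.

So the second variation of area is non-negative for $\psi\ge0$. It is then non-negative for all $\psi$, since it takes the same value on $\psi$ and $|\psi|$. By (R3), $\Sigma$ is flat, a contradiction.

\emph{Case 2: $Q_kd_k/j_k$ is bounded.} Now the rescaled function $\mu$, which is comparable to $j_k^2/(Q_kd_k)$, tends to infinity locally uniformly. By Lemma \ref{lem:gap}, on every compact set and at every fixed scale, $\Sigma_k$ has no $\eta$-gap when $k$ is large. So Lemma \ref{lem:sheets} applies.

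In alternative (ii) of that lemma, the limits $u^1\le u^2$ touch. The graph of $u^2$ solves $G=0$ for the upward normal. The graph of $u^1$ solves $G=0$ for the downward normal, so by \eqref{eq:subodd} it has $G\le0$ for the upward normal. The strong maximum principle gives $u^1=u^2$.

Hence the limit set is a properly embedded surface, and each of its components is attained with multiplicity one or two. Let $\Sigma$ be the component through the origin. It divides $\R^3$ into two open sets $W$ and $W'$. We label them so that, over compact subsets of $\Sigma$, the sheet of $\Sigma_k$ closest to $W'$ has its normal pointing towards $W'$. (If the multiplicity is two, either labelling works.) Let $\nu$ point into $W'$. Then $\Sigma$ solves $G=0$, has $|A|\le2$, and has no $\eta/2$-gap at any scale.

Let $N$ be the part in $W'$ of a tubular neighborhood of $\Sigma$ that avoids the other components of the limit. Every compact subset of $N$ is disjoint from $E_k$ for large $k$. We claim:
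\begin{itemize}
\item[($*$)] If $\gamma\subset W\cap B_\rho$ is a smooth simple closed curve, and $\beta\not\subset\bar B_\rho$ is a closed curve with $\beta\cap\bar B_\rho\subset N$, then the linking number of $\gamma$ and $\beta$ is even.
\end{itemize}

Suppose that it is odd. Choose $\epsilon<\min(1/2,\dist(\gamma,\Sigma)/3)$, and let $Z_0\subset Z$ be the sets of Lemmas \ref{lem:film} and \ref{lem:thick}. For $G_k$ we take the rescaled operators, expressed in terms of the Euclidean normal and second fundamental form.

Choose diffeomorphisms $\Phi_k$ of $\R^3$ that tend to the identity and carry $\Sigma\cap B_{\rho+3}$ into the sheet of $\Sigma_k$ singled out above. Put $V_k=\Phi_k(W')\cap B_{\rho+2}$. For large $k$ the following hold.
\begin{itemize}
\item $Z\cap\partial V_k\subset\Sigma_k\subset E_k$.
\item $\dist(V_k,\gamma)>2\epsilon$, so $Z$ is trapped at every point of $Z\cap V_k$.
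\item $Z$ is the closure of a countable union of coordinate balls of radius at least $\epsilon$. The normal of such a ball extends inwards to a field of length at most one and divergence at most $C/\epsilon$. As $\mu\to\infty$, all these balls are calibrated.
\end{itemize}
Lemma \ref{lem:fill} gives $Z\cap V_k\subset E_k$. But $Z_0$ contains a point of $\beta\cap\bar B_\rho\subset N$, and this point lies in $V_k\setminus E_k$ for large $k$. This proves $(*)$.

By Theorem \ref{thm:bernstein}, $\Sigma$ is a plane. This contradicts $|A|=1$ at the origin.
\end{proof}

\section{The outermost trapped region and the Plateau problem}\label{sec:proofs}

By Theorem \ref{thm:curv} and \eqref{eq:trunc}, the surface $\Sigma_j$ solves $F=0$ once $j$ is large. All points of $\Sigma_j$ in a small normal coordinate ball about $x$ are then flat at the scale $r=c\,d(x)$, for a structural $c>0$. For large $j$, Lemmas \ref{lem:gap} and \ref{lem:pack} apply at this scale and bound the area by $Cr^2$. A covering argument shows that $\Sigma_j$ satisfies both estimates in \eqref{eq:estimates}.

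\begin{proof}[Proof of Theorem \ref{thm:outermost}]
Take $\varphi$ to be a positive constant on $\partial_1\Omega$ and a negative constant on $\partial_2\Omega$. Every trapped region belongs to $\mathcal A_j$ for large $j$, and is then contained in $E_j\cup\partial_2\Omega$.

Thus, for large $j$, the set $E_j$ is non-empty and contains a fixed collar of $\partial_2\Omega$. By Lemma \ref{lem:collar} it avoids a fixed collar of $\partial_1\Omega$. So $E_j\cup\partial_2\Omega$ is itself a trapped region, and $E_j\subset E_k$ for all sufficiently large $k$. We may therefore pass to an increasing subsequence.

Apply Lemma \ref{lem:sheets} in local coordinates. Alternative (ii) cannot occur, since the intervals $[u^1_k,u^2_k]$ on the vertical line through $p$ would increase with $k$ and shrink to a point. So the $\Sigma_j$ converge in $C^2$, with multiplicity one, to a closed embedded $C^{2,\alpha}$-surface. This surface solves $F=0$, satisfies \eqref{eq:estimates}, and bounds the closure of $\bigcup_jE_j$. That closure is a trapped region which contains all others.
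\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plateau}]
Replacing $F$ by $-F(x,-\nu,-A)$ reverses the sign in (F3) and exchanges the roles of $D$ and $D'$. So we may assume (F3), after increasing $L$.

Choose $\varphi$ positive on $D$ and negative on $D'$, with $0$ as a regular value. Scale it down so that, in addition, $F<0$ on the boundary in $\Omega^\circ$ of $E^-=\{0<t\le-\varphi\}$. This boundary has bounded curvature, and its normal extends to a Lipschitz field of length at most one. By \eqref{eq:trunc} and \eqref{eq:calib}, $E^-\in\mathcal A_j$ for large $j$.

Fix such a $j$, so large that $\Sigma=\Sigma_j$ solves $F=0$ and satisfies \eqref{eq:estimates}. Then $E_j$ contains $E^-$ and avoids $\{t<\varphi\}$. Hence $\Sigma$ separates $D$ from $D'$, and $t\ge|\varphi|$ on $\Sigma$ near $\partial\Omega$. This is the non-tangential approach. Every point of $\Gamma$ is a limit of points in $E_j$ and of points outside $E_j$, so $\bar\Sigma\setminus\Sigma=\Gamma$.

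For large $m$, the part of $\Sigma$ where $2^{-m-1}\le d\le2^{-m}$ lies within distance $C2^{-m}$ of $\Gamma$. It is covered by $C2^m$ of the balls in \eqref{eq:estimates}, so its area is at most $C2^{-m}$. Thus $\Sigma$ has finite area.
\end{proof}

\begin{remark}
In \cite{E2} the inner boundary is only assumed to be weakly trapped, and the horizon may coincide with it. This case of Theorem \ref{thm:outermost} is obtained by extending $\Omega$ and $F$ to a collar beyond $\partial_2\Omega$. The collar is then a trapped region.
\end{remark}

\appendix

\section{A Bernstein theorem}\label{sec:bernstein}

This appendix supplies the rigidity statement used in Section \ref{sec:estimate}. No area bound and no stability are assumed. Step 2 below is the small energy argument of Choi and Schoen \cite{CS}. Step 3 is a local Gauss--Bonnet estimate in the spirit of \cite{SS,Il}. Playing large area against close flat sheets, as in Step 4, is a theme of \cite{CM}. For ends of finite total curvature, compare \cite{W1}.

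\begin{theorem}\label{thm:bernstein}
Let $G$ be a model operator. Let $\Sigma\subset\R^3$ be a connected, properly embedded $C^{2,\alpha}$-surface without boundary that has bounded curvature and solves $G=0$. Let $W$ be the component of $\R^3\setminus\Sigma$ out of which $\nu$ points, and let $N$ be the half of a tubular neighborhood of $\Sigma$ into which $\nu$ points. Assume that, for some $\eta>0$, $\Sigma$ has no $\eta$-gap at any scale, and that $(*)$ holds. Then $\Sigma$ is a plane.
\end{theorem}

\begin{proof}
By ellipticity and $G(\nu,0)=0$, the principal curvatures have opposite signs and comparable sizes, or both vanish. So
\begin{equation}\label{eq:qc}
|A|^2\le-C\det A .
\end{equation}
In particular $\Sigma$ is not compact, and $N$ is connected and unbounded. We write $B^\Sigma$ for intrinsic balls.

\emph{Step 1: $\Sigma$ has genus zero.} Otherwise there are simple closed curves $a,b\subset\Sigma$ that cross exactly once. Denote small push-offs into $N$ and into $W$ by $+$ and $-$. The linking numbers of $(a^-,b^+)$ and of $(b^-,a^+)$ differ by the intersection number of $a$ and $b$, so one of them is odd.

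We thus have a simple closed curve $\gamma\subset W\cap B_\rho$ that links a closed curve in $N$ an odd number of times. Add to the latter curve a path in $N$ that leaves $\bar B_\rho$ and returns the same way. This contradicts $(*)$.

\emph{Step 2: For every $\eta'>0$ there is $\epsilon>0$ such that}
\begin{equation}\label{eq:eps}
\int_{B^\Sigma(x,8r)}|A|^2\le\epsilon\quad\Longrightarrow\quad|A|\le\eta'/r\ \text{ on }B^\Sigma(x,4r).
\end{equation}
Let $y$ maximize $(8r-\dist_\Sigma(x,\cdot))|A|$, and put $Q=|A|(y)$. If the conclusion fails, the maximum exceeds $4\eta'$. Then $B^\Sigma(y,2\eta'/Q)\subset B^\Sigma(x,8r)$, and $|A|\le2Q$ on the smaller ball.

Dilate by $Q$. The operator $Q^{-1}G(\nu,QA)$ is a model operator with the same constants, so (R2) gives a H\"older bound for $A$ near $y$. Thus $|A|\ge1/2$ on a ball whose radius is bounded below in terms of $\eta'$. This bounds the scale invariant integral $\int|A|^2$ from below.

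\emph{Step 3: For all $R>0$,}
\begin{equation}\label{eq:GB}
\int_{\Sigma\cap B_R}|A|^2\le CR^{-2}\area(\Sigma\cap B_{2R}).
\end{equation}
For almost every $s$, the sphere $\partial B_s$ is transverse to $\Sigma$. Let $k$ be the curvature vector in $\R^3$ of the curves of intersection. Its components along $\nu$ and along $x/s$ have size at most $|A|$ and $1/s$. Hence
\[
|k|\le\frac{|A|+1/s}{|\nabla^\Sigma|x||}.
\]
By Step 1, a component of $\Sigma\cap\bar B_s$ with $b$ boundary curves has Euler characteristic $2-b$. By Fenchel's theorem, $2\pi b$ is at most the integral of $|k|$ over these curves. The Gauss--Bonnet theorem and \eqref{eq:qc} now give
\[
\int_{\Sigma\cap B_s}|A|^2\le C\int_{\Sigma\cap\partial B_s}|k|\le C\int_{\Sigma\cap\partial B_s}\frac{|A|+1/s}{|\nabla^\Sigma|x||}.
\]
Let $\zeta$ decrease from $1$ to $0$ on $[R,2R]$, with $|\zeta'|\le2/R$. Multiply by $-(\zeta^2)'(s)$ and integrate in $s$. The coarea formula gives
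\[
\int_\Sigma\zeta^2|A|^2\le C\int_\Sigma\zeta\,|\zeta'|\,(|A|+1/R),
\]
and \eqref{eq:GB} follows from the Cauchy--Schwarz inequality.

\emph{Step 4: $\Sigma$ has quadratic area growth and finite total curvature.} Take $\eta'$ as in Lemma \ref{lem:pack} and $\epsilon$ as in Step 2. Let $S_r$ be the set of points $x$ that satisfy the hypothesis of \eqref{eq:eps}. These sets increase as $r$ decreases, and they exhaust $\Sigma$. The points of $S_r$ are flat at scale $r$. So Lemma \ref{lem:pack} gives, for all $y\in\R^3$ and $R\ge r$,
\begin{equation}\label{eq:flat}
\area(S_r\cap B(y,R))\le CR^3/r .
\end{equation}
If $x\in S_s\setminus S_{2s}$, then $\int_{\Sigma\cap B(x,16s)}|A|^2>\epsilon$. For $s\le R/16$, Fubini's theorem and \eqref{eq:flat} yield
\begin{align*}
\epsilon\,\area\big((S_s\setminus S_{2s})\cap B_R\big)&\le\int_{\Sigma\cap B_{2R}}|A|^2(y)\,\area\big(S_s\cap B(y,16s)\big)\,dy\\
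&\le Cs^2\int_{\Sigma\cap B_{2R}}|A|^2 .
\end{align*}
Let $r=\theta R$ with $\theta\le1/8$. Sum over $s=r/2,r/4,\dots$, and add \eqref{eq:flat}. We obtain
\[
\area(\Sigma\cap B_R)\le\frac{CR^2}{\theta}+C\theta^2R^2\int_{\Sigma\cap B_{2R}}|A|^2 .
\]
By \eqref{eq:GB}, the area ratio $a(R)=R^{-2}\area(\Sigma\cap B_R)$ therefore satisfies
\[
a(R)\le C/\theta+C\theta^2a(4R).
\]
Fix $\theta$ with $C\theta^2\le1/8$. As the curvature is bounded, all points are flat at one fixed scale, so Lemma \ref{lem:pack} gives $a(R)\le C'R$ for $R\geq 1$. Thus $8^{-m}a(4^mR)\to0$ as $m\to\infty$, and iteration shows that $a$ is bounded. By \eqref{eq:GB}, $\int_\Sigma|A|^2<\infty$.

\emph{Step 5: The ends.} By Steps 2 and 4, $|x|\,|A|(x)\to0$ as $|x|\to\infty$. Let $\sigma(s)$ be a unit speed minimizing geodesic from a fixed point of $\Sigma$. Since $\Sigma$ is proper, $|\sigma(s)|\to\infty$ as $s\to\infty$, uniformly in $\sigma$. Hence
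\[
(\sigma\cdot\sigma')'=1-(\sigma\cdot\nu)A(\sigma',\sigma')=1+o(1).
\]
So $\sigma\cdot\sigma'=s+o(s)$, while $|\sigma|\le s+C$. It follows that $|\nabla^\Sigma|x||\to1$, that is, $x\cdot\nu=o(|x|)$. In particular $|x|$ has no critical points outside a compact set, and $\Sigma\cap\bar B_R$ is connected for large $R$.

Dilate by $1/R$, and let $c$ be a curve in which $\Sigma$ meets the unit sphere. As $R\to\infty$, its geodesic curvature in the sphere tends to $0$, and its geodesic curvature in $\Sigma$ tends to $1$. So $c$ follows a great circle in $C^1$ over any bounded length, with $\nu$ nearly constant.

After length $2\pi$ the curve returns close to its starting point, with nearly the same normal. By Lemma \ref{lem:pack} the two points lie on one small, nearly planar graph, which meets the sphere in a single arc. Therefore $c$ closes up, with length $2\pi+o(1)$.

\emph{Step 6: Conclusion.} Suppose that for arbitrarily large $R$ there are two such curves $c_1$ and $c_2$. They are disjoint, so they are close to the same great circle. If $c_2$ lies on the side of $c_1$ into which $\nu$ points, then the sheets of $\Sigma$ through them form an $\eta$-gap. So $c_2$ lies on the other side.

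Push $c_1$ slightly along the sphere into $W$. We obtain a curve $\gamma\subset W$ that separates $c_1$ from $c_2$ in the sphere. Since $\Sigma$ is connected inside the unit ball, there is a path in $\Sigma$ that starts at radius $3$, enters the unit ball through $c_1$, leaves it through $c_2$, and returns to radius $3$, with no other crossings of the unit sphere. Push this path slightly into $N$, and close it up outside $\bar B_2$.

The resulting curve $\beta$ crosses the unit sphere exactly once in each of the two discs bounded by $\gamma$. So it links $\gamma$ once, contrary to $(*)$.

Hence there is only one curve, and by Step 1 the surface $\Sigma\cap\bar B_R$ is a disc. By Step 5 the total geodesic curvature of its boundary tends to $2\pi$. The Gauss--Bonnet theorem gives $\int_\Sigma\det A=0$. By \eqref{eq:qc}, $A\equiv0$.
\end{proof}

\end{document}
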